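\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.2cm]{geometry}
\usepackage{microtype,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F_2}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fB}{\mathfrak B}
\newcommand{\PB}{\mathrm{PB}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\geo}{\mathrm{geom}}
\newcommand{\pigeom}{\pi_1^{\mathrm{geom}}}
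\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\dlog}{dlog}
\title{\bfseries Infinite \'etale towers of smooth arithmetic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct a smooth projective curve over the ring of integers of a number
field whose geometric \'etale fundamental group is infinite. It carries an
infinite tower of \'etale Galois covers in which a section splits completely,
and every curve in the tower has good reduction at every prime. Smooth curves
with infinite geometric fundamental group exist in every genus $g\ge2$, and in
no smaller genus. The earlier Golod--Shafarevich towers of arithmetic surfaces,
due to Keller and Pagano and to Chenal, have singular fibres. Our proof does
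not count Galois relations over a given number field. We bound the braid
monodromy of a tetrahedral orbit moving on the projective line, build a tower
over a finite cover of the parameter space, and choose the number field last.
\end{abstract}

\section{Introduction}\label{sec:introduction}

Bost and Charles asked whether a regular arithmetic surface over $\Spec\Z$
with a section can have infinite \'etale fundamental group
\cite[Section~9.3.4]{BC}. Keller and Pagano \cite{KP} and, independently,
Chenal \cite{Chenal} showed that it can. This is a two-dimensional counterpart
of the infinite class field towers of Golod and Shafarevich \cite{GS}.
Both constructions begin with a hyperelliptic curve over $\Q$ of very large
genus $g$ with $O(g/\log g)$ primes of bad reduction, and the resulting
surfaces have singular fibres.

Over $\Z$ this cannot be avoided: by the theorem of Fontaine and Abrashkin,
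there is no smooth proper curve of positive genus over $\Spec\Z$
\cite{Fontaine,Abrashkin}. Over larger number fields such curves exist, so one
can ask for a tower with no ramification and no bad reduction anywhere.

\begin{question}
Is there a number field $K$ and a smooth projective curve over $\OO_K$ with an
infinite tower of geometrically connected finite \'etale covers?
\end{question}

Geometric connectedness excludes the covers that come from a class field
tower of $K$. The difficulty of the question is described in
\cite[Section~1.4]{KP}. Keller and Pagano first worked with hyperelliptic
curves of unit discriminant over number fields. The number of obstructions to
continuing a tower then grows with the $2$-Selmer group of the field. This
defeated the examples they tried, and they came to expect that under natural
extra hypotheses it always would. Their construction succeeded after they
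returned to $\Q$ and allowed many bad primes.

We answer the question affirmatively. By a \emph{smooth curve} over a scheme
we mean a smooth projective morphism whose fibres are geometrically connected
curves. For a smooth curve $S$ over $\OO_K$, put
\begin{equation}\label{eq:pigeom}
 \pigeom(S)=\im\bigl(\pi_1(S_{\overline K})\longrightarrow\pi_1(S)\bigr).
\end{equation}

\begin{theorem}\label{thm:tower}
There are a number field $K$, a smooth curve $S$ of genus $9$ over $\OO_K$,
a section $s:\Spec\OO_K\to S$, and a tower
\[
 \cdots\longrightarrow S_{n+1}\longrightarrow S_n\longrightarrow\cdots
 \longrightarrow S_0=S
\]
such that, for every $n\ge0$:
\begin{enumerate}[label=(\roman*)]
\item $S_n\to S$ is a finite \'etale Galois cover of degree $2^n$;
\item $S_n$ is a smooth curve over $\OO_K$, so in particular all its fibres
are geometrically connected;
\item the inverse image of $s$ in $S_n$ is a disjoint union of $2^n$ sections.
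\end{enumerate}
Consequently $\pigeom(S)$ is infinite.
\end{theorem}

Keller and Pagano use their tower to answer a question of Venkatesh: they
find curves over $\Q$ whose logarithmic conductor is at most linear in the
genus. On the generic fibres of our tower the conductor disappears.

\begin{corollary}\label{cor:conductor}
Over the field $K$ of Theorem~\ref{thm:tower}, the curves $C_n=(S_n)_K$ form
an \'etale tower with
\[
 g(C_n)=1+2^{n+3},\qquad \#C_n(K)\ge2^n.
\]
Each $C_n$ has good reduction at every finite place of $K$, and its Jacobian
has conductor $(1)$.
\end{corollary}

Large genus plays no role in the construction, and we can determine exactly
the genera in which the phenomenon occurs.

\begin{theorem}\label{thm:genus}
Let $g\ge0$. There exist a number field $K$ and a smooth curve $S$ of genus
$g$ over $\OO_K$, with a section, such that $\pigeom(S)$ is infinite, if and
only if $g\ge2$.
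\end{theorem}

The finiteness for $g\le1$ is known \cite{BC,Steklov}. The new assertion is
the existence for every $g\ge2$. The fields $K$ come from a local-global
principle and are not explicit.

\subsection{Method of proof}

Let the tetrahedral group $A\simeq A_4$ act on $\PP^1$, and let $V=(\Z/2)^2$.
A point $a$ with trivial stabilizer has an orbit of twelve points. We attach
to it a $V$-cover $C_a\to\PP^1$ of genus $9$ branched along this orbit. As $a$
varies we get a family of curves over a base $B$, which is the projective line
with fourteen points removed. At every odd prime the general member of the
family has good reduction, and there covers of $2$-power degree cause no
trouble.

At $2$, we place $a$ at distance $|4|$ from a vertex of the tetrahedron. The
twelve points then fall into four clusters of three, and $C_a$ has good
ordinary reduction. The $2$-power covers of $C_a$ that are \'etale on its
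smooth model are governed by the pro-$2$ free product
\[
 \Pi=V*V*V*V.
\]
The Hilbert series of its group algebra is $(1+\tau)^2/(1-6\tau-3\tau^2)$, so
the graded pieces of this algebra grow like $(3+2\sqrt3)^d$.

We need an infinite quotient of $\Pi$ that is invariant under a subgroup of
finite index in the monodromy group of the family. Invariance is imposed by
relations, and we must count them by depth. The group $\pi_1(B(\C))$ is free of
rank $13$, which is too large for a direct count. However, $A_4$ has only seven
nontrivial cyclic subgroups. It follows that the cross-ratios of the twelve
points generate a group of rank at most $6$ modulo constants. Kohno's theorem
on the Knizhnik--Zamolodchikov connection then shows that $O(6^d)$ relations of
depth $d$ suffice. The proof rests on the inequality
\begin{equation}\label{eq:margin}
 6<3+2\sqrt3=6.46\ldots
\end{equation}
After discarding the monodromy of small depth, a Golod--Shafarevich inequality
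gives the required quotient.

This produces a tower over a finite \'etale cover $B'$ of $B$. We work over
$\Q(\zeta_{12})$, which has class number one and a single prime above $2$. This
allows us to choose $B'$ geometrically connected, with a $2$-adic disc on which
the whole tower has good reduction. A theorem of Moret-Bailly then supplies a
point of $B'$ that is integral at all odd primes and lies in this disc, or a
conjugate of it, at all primes above $2$. Its field of definition is $K$. The
Galois group of $K$ acts trivially on the quotient by construction, so the
class group and the units of $K$ never enter.

\subsection{Related work}

The problem and the choice of pro-$2$ covers come from \cite{KP} and
\cite{Chenal}. From \cite{Chenal} we take the idea of starting with the
fundamental group of the fibre at $2$ and imposing relations
$\sigma(x)x^{-1}$ to make a quotient invariant. There the fibre at $2$ is
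totally degenerate and $\sigma$ runs over generators of a Galois group. Here
that fibre is smooth and $\sigma$ runs over braids. Our form of the
Golod--Shafarevich inequality is a variant of Vinberg's
\cite{Vinberg,Ershov}. Adding infinitely many deep relations goes back to
Golod, and is used for number fields in \cite{HMR}.

Bogomolov and Katzarkov \cite{BK} proposed studying quotients of a surface
group that are invariant under monodromy after a base change. The recent
counterexample \cite{OpenAI} to the Shafarevich conjecture on holomorphic
convexity proves such a quotient infinite, by applying a weighted
Golod--Shafarevich inequality to the relations imposed by deep elements of the
monodromy group. Section~\ref{sec:quotient} uses the same mechanism. The
family in \cite{OpenAI} has $48$ points colliding in pairs and is studied over
$\C$. We need a family that also has good reduction at every prime. The
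tetrahedral family, the bound on its monodromy through cross-ratios, and the
passage to an integral point are what make this possible.

Steklov \cite{Steklov} proves that every open subgroup of $\pigeom(S)$ has
finite abelianization. Thus no tower as in Theorem~\ref{thm:tower} is
virtually solvable.

\subsection{Layout of the paper}

Section~\ref{sec:preliminaries} states the results we cite and proves the
inequality for $\Pi$. Section~\ref{sec:family} constructs the family and its
model at $2$. Section~\ref{sec:invariant} bounds the monodromy and builds the
tower over $B'$. The main theorems are deduced in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{Fundamental groups and models}\label{sec:conventions}

A superscript $(2)$ denotes the maximal pro-$2$ quotient. Homomorphisms of
profinite groups are continuous. We use the following standard facts.

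\begin{enumerate}[label=(F\arabic*)]
\item\label{F:split} Let $X\to Z$ be a smooth curve with a section $P$, where
$Z$ is connected and noetherian and $2$ is invertible on $Z$. Let $\bar z$ be
a geometric point and $H=\pi_1(X_{\bar z},P)^{(2)}$. The quotient of
$\pi_1(X)$ by the image of $\ker(\pi_1(X_{\bar z})\to H)$ is a semidirect
product $H\rtimes\pi_1(Z)$, in which $P$ embeds the second factor
\cite[XIII, 4.3 and 4.4]{SGA1}. This is compatible with base change. In
particular, suppose that $q:H\to Q$ satisfies $q\circ\sigma=q$ for all
$\sigma\in\pi_1(Z)$. Then $q$ extends uniquely to a homomorphism
$\pi_1(X)\to Q$ that is trivial on $P_*\pi_1(Z)$.

\item\label{F:sp} Let $X$ be a smooth curve over a strictly henselian
noetherian local ring, with closed fibre $X_s$. Then $\pi_1(X_s)=\pi_1(X)$,
and the fundamental group of every geometric fibre surjects onto $\pi_1(X)$
\cite[Tag~0A48]{Stacks}, \cite[X, 2.4]{SGA1}.

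\item\label{F:DS} For a smooth curve $Y$ over $\overline{\mathbb F}_2$, the
group $\pi_1(Y)^{(2)}$ is a free pro-$2$ group, whose rank is the $2$-rank
$r(Y)$. If $Y\to\PP^1$ is Galois with group a $2$-group of order $n$ and
ramification indices $e_y$, then
$r(Y)-1=-n+\sum_{y\in Y}(e_y-1)$. These are the theorems of Shafarevich and
Deuring--Shafarevich; see \cite[Section~1]{Crew}.

\item\label{F:min} For a curve of genus at least $2$, the minimal regular
model over a Dedekind scheme commutes with localization and strict
henselization. A smooth model, if there is one, is the minimal regular model
\cite[Sections~9.3 and~10.1]{Liu}.
\end{enumerate}

\begin{proposition}\label{prop:free}
Let $X$ be a smooth curve of genus at least $2$ over $\OO_K$. Let $\Theta$ be a
finite group of $K$-automorphisms of $X_K$ acting freely on $X_{\overline K}$.
Then $\Theta$ acts freely on $X$. Hence $X/\Theta$ is a smooth curve over
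$\OO_K$ and $X\to X/\Theta$ is finite \'etale.
\end{proposition}

\begin{proof}
The action extends to $X$ by \ref{F:min}. Let $\theta\ne1$. Its fixed locus is
the inverse image of the diagonal of $X\times_{\OO_K}X$ under
$(\mathrm{id},\theta)$, so it is locally defined by one equation. It misses
the generic fibre, so it is supported on a union of closed fibres. The
automorphism scheme of $X$ is unramified and separated over $\OO_K$
\cite[Theorem~1.11]{DM}, so $\theta$ is not the identity on any fibre. The
fixed locus is therefore empty.
\end{proof}

\subsection{Integral points}

The following is a case of \cite[Th\'eor\`eme~1.3]{MB}. No condition is imposed
at the archimedean places, so the Skolem datum is incomplete in the sense of
that paper. The case $\Sigma=\varnothing$ is Rumely's theorem \cite{Rumely}.

\begin{proposition}[Moret-Bailly]\label{prop:MB}
Let $k$ be a number field and $\Sigma$ a finite set of finite places. Let $X$
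be an irreducible separated scheme of finite type over $\OO_k[1/\Sigma]$ that
surjects onto $\Spec\OO_k[1/\Sigma]$ and has smooth geometrically irreducible
generic fibre. For $v\in\Sigma$, let $L_v/k_v$ be a finite Galois extension
and let $\Omega_v\subset X(L_v)$ be a nonempty open set stable under
$\Gal(L_v/k_v)$. Then there are a finite extension $K/k$ and a point
$b\in X(\OO_K[1/\Sigma])$ such that, for $v\in\Sigma$, every $k$-embedding
$K\to\overline{k_v}$ has image in $L_v$ and sends $b$ into $\Omega_v$.
\end{proposition}

\subsection{Pure braids}\label{sec:braids}

Let $\PB_n$ be the fundamental group of the space of $n$-tuples
$(z_1,\ldots,z_n)$ of distinct complex numbers, and write $\gamma_d$ for the
terms of the lower central series. Let $\mathfrak t=\bigoplus_{d\ge1}\mathfrak
t_d$ be the graded complex Lie algebra with generators $t_{\alpha\beta}$ of
degree one subject to the infinitesimal braid relations. The
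Knizhnik--Zamolodchikov form
\begin{equation}\label{eq:KZ}
 \kappa=\sum_{\alpha<\beta}t_{\alpha\beta}\dlog(z_\alpha-z_\beta)
\end{equation}
defines a flat connection, with monodromy
$\mu:\PB_n\to\exp\widehat{\mathfrak t}$. We use three facts.

\begin{enumerate}[label=(B\arabic*)]
\item\label{B:FR} The groups $\gamma_d\PB_n/\gamma_{d+1}\PB_n$ are free abelian
of finite rank \cite{FR}.
\item\label{B:Kohno} For $w\in\gamma_d\PB_n$, the series $\log\mu(w)$ has no
terms of degree less than $d$. Its term of degree $d$ induces an isomorphism
$(\gamma_d\PB_n/\gamma_{d+1}\PB_n)\otimes\C\simeq\mathfrak t_d$ \cite{Kohno}.
\item\label{B:Artin} The group $\PB_n$ acts on the free group
$F=\pi_1(\C\setminus\{z_1,\ldots,z_n\})$, based far out on the positive real
axis. It sends each meridian, including the one at infinity, to a conjugate.
It therefore acts trivially on $F/\gamma_2F$, and so $\gamma_d\PB_n$ acts
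trivially on $F/\gamma_{d+1}F$ \cite{Andreadakis}.
\end{enumerate}

\subsection{A Golod--Shafarevich inequality for a free product}

For a finitely generated pro-$2$ group $\Gamma$, let $I$ be the augmentation
ideal of $\F[[\Gamma]]$, and put
$D_d\Gamma=\{g\in\Gamma:g-1\in I^d\}$. These are open characteristic subgroups
with trivial intersection. We have $\gamma_d\Gamma\subset D_d\Gamma$, and
$D_2\Gamma$ is the Frattini subgroup.

\begin{proposition}\label{prop:GS}
Let $\Pi$ be the pro-$2$ completion of $V_0*V_1*V_2*V_3$, where each $V_j$ is
isomorphic to $(\Z/2)^2$. Let $(r_i)$ be a finite or countable family with
$r_i\in D_{d_i}\Pi$ and $d_i\ge2$. Suppose that, for some $0<\tau<1$,
\begin{equation}\label{eq:GS}
 \frac4{(1+\tau)^2}-3+\sum_i\tau^{d_i}<0.
\end{equation}
Then the quotient $\Gamma$ of $\Pi$ by the closed normal subgroup generated by
the $r_i$ is infinite.
\end{proposition}

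\begin{proof}
Suppose that $\Gamma$ is finite. Put $E=\F[\Gamma]$, with augmentation ideal
$I$, and let
\[
 h(\tau)=\sum_{n\ge0}\dim(I^n/I^{n+1})\,\tau^n,\qquad a_n=\dim E/I^n,
\]
where $a_n=0$ for $n\le0$. Since $d_i\ge2$, we have
$\Gamma/D_2\Gamma=V_0\times\cdots\times V_3$. In particular, each $V_j$ embeds
in $\Gamma$. Let $I_j$ be the augmentation ideal of $\F[V_j]$, and consider the
right $E$-module $M=\bigoplus_jI_jE$. The sum map $\Sigma:M\to I$ is
surjective, because the $V_j$ generate $\Gamma$.

We first describe $\ker\Sigma$. There is a continuous map $\partial:\Pi\to M$
with $\partial(gg')=\partial(g)g'+\partial(g')$ that sends $v\in V_j$ to the
element $v-1$ of the $j$th summand. Indeed, such a map is the same as a lift of
$\Pi\to\Gamma$ to the finite $2$-group $\Gamma\ltimes M$, and the universal
property of $\Pi$ applies. Extend $\partial$ linearly to $\F[[\Pi]]$. If
$\varepsilon$ is the augmentation and $\widehat I$ its kernel, then
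\[
 \partial(\alpha\beta)=\partial(\alpha)\beta+\varepsilon(\alpha)\partial(\beta).
\]
Thus $\partial:\widehat I\to M$ is a surjection of right modules, it maps
$\widehat I^{\,n}$ into $MI^{n-1}$, and $\Sigma\circ\partial$ is the natural
map $\widehat I\to I$. The kernel of the latter map is the closed span of the
elements $\alpha(r_i-1)\beta$. As $r_i$ acts trivially on $M$, we have
$\partial(\alpha(r_i-1)\beta)=\varepsilon(\alpha)\partial(r_i)\beta$. Hence
\[
 \ker\Sigma=\sum_i\partial(r_i)E,\qquad \partial(r_i)\in MI^{d_i-1}.
\]
Since $\Sigma(MI^{n-1})=I^n$, for $n\ge1$ we obtain an exact sequence
\[
 \bigoplus_{d_i<n}E/I^{n-d_i}\longrightarrow M/MI^{n-1}\longrightarrow
 I/I^n\longrightarrow0.
\]
Put $b_{j,n}=\dim E/(I_jE+I^n)$. The space $I_jE/I_jI^{n-1}$ surjects onto
$(I_jE+I^n)/I^n$, which has dimension $a_n-b_{j,n}$. Therefore
\begin{equation}\label{eq:count}
 \sum_{j=0}^3(a_n-b_{j,n})\le a_n-1+\sum_ia_{n-d_i}\qquad(n\ge1).
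\end{equation}

To bound $b_{j,n}$ we use Jennings's basis \cite{Jennings}. Choose elements
$g_1,g_2,\ldots$ lifting bases of the successive quotients
$D_d\Gamma/D_{d+1}\Gamma$, in order of increasing weight $d$, such that $g_1$
and $g_2$ generate $V_j$. The ordered products
$\prod_m(g_m-1)^{\epsilon_m}$ with $\epsilon_m\in\{0,1\}$ form a basis of $E$,
and those of total weight at least $n$ form a basis of $I^n$. A product that
involves $g_1$ or $g_2$ lies in $I_jE$. The remaining products have generating
polynomial $h(\tau)/(1+\tau)^2$. Consequently
\[
 \sum_{n\ge1}a_n\tau^n=\frac{\tau h(\tau)}{1-\tau},\qquad
 \sum_{n\ge1}b_{j,n}\tau^n\le\frac{\tau h(\tau)}{(1-\tau)(1+\tau)^2}.
\]
Multiplying \eqref{eq:count} by $\tau^n$ and summing gives
\[
 h(\tau)\Bigl(\frac4{(1+\tau)^2}-3+\sum_i\tau^{d_i}\Bigr)\ge1,
\]
which contradicts \eqref{eq:GS}.
\end{proof}

\section{The starting family}\label{sec:family}

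From now on $k=\Q(\zeta_{12})=\Q(\sqrt{-1},\omega)$, where $\omega$ is a
primitive cube root of unity. This field is totally complex of class number
one. It has a unique prime $\fp$ above $2$, because $2$ is inert in
$\Q(\omega)$ and ramified in $\Q(\sqrt{-1})$. We put $V=(\Z/2)^2$.

\subsection{The curves and their branch points}

The M\"obius transformations
\begin{equation}\label{eq:group}
 \rho(x)=\omega x,\qquad v_1(x)=\frac{1-x}{1+2x}
\end{equation}
permute the four points $0,1,\omega,\omega^2$. The involution $v_1$ exchanges
$0$ with $1$ and $\omega$ with $\omega^2$. Hence $\rho$ and $v_1$ generate a
group $A\simeq A_4$. Its normal Klein subgroup consists of $v_0=1$ and
$v_j=\rho^{j-1}v_1\rho^{1-j}$ for $j=1,2,3$. Each element of $A$ is uniquely of
the form $v_j\rho^l$ with $0\le j\le3$ and $0\le l\le2$.

In the coordinate $\xi=(1-x)/((\omega-1)x)$, the four points become
$\infty,0,-\omega^2,1$. Since $\omega^2$ and $1+\omega^2=-\omega$ are units,
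these are pairwise disjoint sections of the $\xi$-line $\PP^1_{\OO_k}$. An
automorphism of $\PP^1_k$ permuting them extends over $\OO_k$. Thus $A$ acts on
$\PP^1_{\OO_k}$, and it acts faithfully on every fibre.

Let $\cB\subset\PP^1_{\OO_k[1/2]}$ be the open subscheme of the $\xi$-line on
which $A$ acts freely, and put $B=\cB_k$. By faithfulness, $\cB$ meets every
fibre, including the fibre above $3$. The curve $B$ is the complement of
fourteen geometric points. Let $a$ be the tautological section of $\PP^1_\cB$.
The twelve sections
\begin{equation}\label{eq:points}
 a_{j,l}=v_j\rho^l(a)\qquad(0\le j\le3,\ 0\le l\le2)
\end{equation}
are pairwise disjoint. Let $z$ be the coordinate on $\PP^1_\cB$ in which
$a_{0,0},a_{0,1},a_{0,2}$ are $\infty,0,1$. For $(j,l)\ne(0,0)$, put
$z_{j,l}=z(a_{j,l})$. These are eleven regular functions on $\cB$ whose
differences are units. Define
\[
 \phi_0=\prod_{j=1}^3(z-z_{j,0}),\qquad
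 \phi_l=\prod_{j=0}^3(z-z_{j,l})\quad(l=1,2),
\]
and let $\cC$ be the normalization of $\PP^1_\cB$ in the extension given by
\begin{equation}\label{eq:curve}
 y_1^2=\phi_1/\phi_0,\qquad y_2^2=\phi_2/\phi_0.
\end{equation}

\begin{proposition}\label{prop:family}
The morphism $\cC\to\cB$ is a smooth curve of genus $9$. Each geometric fibre
is a $V$-cover of $\PP^1$ branched exactly at the twelve points $a_{j,l}$, with
ramification index two. There is a section $P$ above $z=\infty$ on which
$y_2/y_1=1$.
\end{proposition}

\begin{proof}
Since $2$ is invertible, the cover is \'etale away from the sections
\eqref{eq:points}. Along each of them, exactly two of the functions
$\phi_1/\phi_0$, $\phi_2/\phi_0$, $\phi_2/\phi_1$ have a simple zero or pole,
and the third is a unit. \'Etale locally along that section, the cover is
therefore two copies of $\eta^2=t$, with $t$ a local equation of the section.
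This proves smoothness and the statement on ramification. None of the three
functions is a square on a geometric fibre, so the fibres are geometrically
connected. The Riemann--Hurwitz formula gives $2g-2=-8+12\cdot2=16$. Finally,
$(y_2/y_1)^2=\phi_2/\phi_1$ takes the value $1$ at $z=\infty$. The two points
above $\infty$ are thus the sections $y_2/y_1=\pm1$.
\end{proof}

The next proposition is the reason for using a group orbit.

\begin{proposition}\label{prop:rank}
Number the eleven functions $z_{j,l}$ as $z_1,\ldots,z_{11}$. The differential
forms $\dlog(z_\alpha-z_\beta)$ on $B_\C$ span a complex vector space of
dimension at most $6$.
\end{proposition}

\begin{proof}
Choose matrices representing the elements of $A$, and let $\mathbf a$ be a
vector of homogeneous coordinates of $a$. For two of the twelve points
$p=\delta(a)$ and $p'=\delta'(a)$, put
$[p,p']=\det(\delta\mathbf a,\delta'\mathbf a)$. If $\delta\ne\delta'$, this is
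a nonzero quadratic form in $\mathbf a$ whose zeros are the two fixed points of
$\delta^{-1}\delta'$. The nontrivial elements of a finite cyclic subgroup of
$\mathrm{PGL}_2(\C)$ all have the same fixed points. The group $A_4$ has seven
nontrivial cyclic subgroups, four of order three and three of order two. Hence
every bracket is a constant multiple of one of seven quadratic forms
$q_1,\ldots,q_7$.

Write $p_\infty,p_0,p_1$ for $a_{0,0},a_{0,1},a_{0,2}$. For distinct points
$p,p'$ of the orbit other than $p_\infty$, the Pl\"ucker relation gives
\[
 z(p)=\frac{[p,p_0][p_1,p_\infty]}{[p,p_\infty][p_1,p_0]},\qquad
 z(p)-z(p')=\pm\frac{[p,p'][p_0,p_\infty][p_1,p_\infty]}
                    {[p,p_\infty][p',p_\infty][p_1,p_0]}.
\]
Thus each $z_\alpha-z_\beta$ is a constant times a monomial of total degree
zero in $q_1,\ldots,q_7$. Its logarithmic derivative is a linear combination of
the six forms $\dlog(q_i/q_7)$.
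\end{proof}

\subsection{The model at 2}\label{sec:two}

Fix an algebraic closure $\overline{k_\fp}$. Let $k_\fp^{\nr}$ be the maximal
unramified extension of $k_\fp$, with ring of integers $\OO^{\nr}$. Put
\begin{equation}\label{eq:R}
 R=\bigcup_L\OO_L[[u]],\qquad T=\Spec R[1/2],
\end{equation}
where $L$ runs over the finite unramified extensions of $k_\fp$. The ring $R$
is the strict henselization of $\OO_{k_\fp}[[u]]$. It is a regular local ring
with residue field $\overline{\mathbb F}_2$.

In this subsection we use the coordinate $x$, and we take $a=4(1+u)$. Then
$a_{j,l}\in R$, and $a_{j,l}$ reduces to $v_j(0)$. The formula
\[
 v_1(\alpha)-v_1(\beta)=\frac{-3(\alpha-\beta)}{(1+2\alpha)(1+2\beta)}
\]
and the fact that $1-\omega$ is a unit of $R$ give
\begin{equation}\label{eq:clusters}
 a_{j,l}-a_{j,l'}\in4R^\times\quad(l\ne l'),\qquad
 a_{j,l}-a_{j',l'}\in R^\times\quad(j\ne j').
\end{equation}
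In particular, the twelve points are distinct on $T$. So $a=4(1+u)$ defines a
morphism $T\to B$.

\begin{proposition}\label{prop:model}
The curve $\cC_T$, its section $P$, and the action of $V$ extend to a smooth
curve $\cC_R$ over $R$. The closed fibre $C_s$ of $\cC_R$ is a $V$-cover of
$\PP^1_{\overline{\mathbb F}_2}$ that is totally ramified above
$0,1,\omega,\omega^2$ and unramified elsewhere.
\end{proposition}

\begin{proof}
For $l=1,2$, put $f_{j,l}=(x-a_{j,l})/(x-a_{j,0})$. Comparing divisors and one
value gives
\[
 z=-\omega f_{0,1},\qquad z-1=\omega^2f_{0,2},\qquad
 \frac{z-z_{j,l}}{z-z_{j,0}}=\frac{f_{j,l}}{f_{j,l}(a_{0,0})}\quad(j\ge1).
\]
The constants $-\omega$ and $\omega^2$ are squares in $k$. By
\eqref{eq:clusters}, we have $f_{j,l}(a_{0,0})\in1+4R$ for $j\ge1$. Every
element $1+4r$ of $1+4R$ is a square, because $\eta^2+\eta=r$ has a solution in
the strictly henselian ring $R$ and $(1+2\eta)^2=1+4r$. Therefore $\cC_T$ is
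the $V$-cover of $\PP^1_T$ obtained by adjoining
\begin{equation}\label{eq:roots}
 \sqrt{f_{0,l}f_{1,l}f_{2,l}f_{3,l}}\qquad(l=1,2).
\end{equation}

We first treat one cluster. Fix $j$, and put $t=1/(x-a_{j,0})$ and
$c_l=(a_{j,0}-a_{j,l})/4$. Then $f_{j,l}=1+4c_lt$, and $c_1$, $c_2$,
$c_1-c_2$ are units. Let $\mathcal Z_j\subset\PP^2_R$ be the conic
\begin{equation}\label{eq:conic}
 c_2(Y_1^2+Y_1Z)=c_1(Y_2^2+Y_2Z).
\end{equation}
In characteristic two, the partial derivatives of this equation vanish
simultaneously only at $(Y_1:Y_2:Z)=(c_1:c_2:0)$. That point is not on the
conic, since $c_1c_2(c_1-c_2)$ is a unit. Hence $\mathcal Z_j$ is smooth over
$R$.

The forms $Y_1^2+Y_1Z$ and $c_1Z^2$ have no common zero on $\mathcal Z_j$. So
$t=(Y_1^2+Y_1Z)/(c_1Z^2)$ defines a finite flat morphism
$\mathcal Z_j\to\PP^1_R$ of degree four. Over $t\ne\infty$, in the coordinates
$\eta_l=Y_l/Z$, it is given by
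\[
 \eta_l^2+\eta_l=c_lt,\qquad (1+2\eta_l)^2=f_{j,l}\qquad(l=1,2).
\]
The involutions $Y_l\mapsto-Y_l-Z$ define an action of $V$. The morphism is
\'etale above every point of the closed fibre of $\PP^1_R$ other than
$x=v_j(0)$. Above that point there is a single point, given by $Z=0$, and it is
fixed by $V$.

Let $\mathcal Y$ be the fibre product of $\mathcal Z_0,\ldots,\mathcal Z_3$
over $\PP^1_R$. Above any point of the closed fibre of $\PP^1_R$, at least
three of the four factors are \'etale. Thus $\mathcal Y$ is smooth along its
closed fibre, and hence smooth over $R$ by properness. The group $V^4$ acts on
$\mathcal Y$. The stabilizer of a point of the closed fibre is the $j$th factor
$V$ if the point lies above $v_j(0)$, and is trivial otherwise. These
stabilizers generate the abelian group $V^4$, so the closed fibre is connected.

Let $\Delta$ be the kernel of the sum map $V^4\to V$. It meets each factor
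trivially. So it acts freely on the closed fibre, and hence on $\mathcal Y$.
Therefore $\cC_R=\mathcal Y/\Delta$ is a smooth curve over $R$, and its closed
fibre has the stated ramification. Its function field is generated over that of
$\PP^1_R$ by the elements \eqref{eq:roots}, so its restriction to $T$ is
$\cC_T$. Finally, $P$ lifts the section $x=a_{0,0}$ of $\PP^1_R$. It extends
over $R$ because $\cC_R\to\PP^1_R$ is finite and $R$ is normal.
\end{proof}

\subsection{The fundamental group of the closed fibre}

Let $\bar b$ be the $\overline{k_\fp}$-point $u=0$ of $T$. We use it as base
point for $T$, $B$ and $\cB$. Fix a field isomorphism
$\overline{k_\fp}\simeq\C$, so that $\bar b$ is also a point of $B(\C)$. Put
\[
 H=\pi_1(\cC_{\bar b},P)^{(2)},\qquad
 H_s=\pi_1(\cC_R,P)^{(2)}=\pi_1(C_s,P)^{(2)}.
\]
By \ref{F:sp}, there is a surjection $\spe:H\to H_s$.

Let $\Lambda$ be the Galois group over $\C(z)$ of the maximal pro-$2$ \'etale
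cover of $\cC_{\bar b}$. It is an extension of $V$ by $H$. Let
$x_1,\ldots,x_{11}$ be standard meridians that freely generate
$F=\pi_1(\C\setminus\{z_\alpha(\bar b)\})$. A Galois cover of $\PP^1$ that
dominates $\cC_{\bar b}$ is \'etale over it exactly when it is branched only at
the twelve points, with index two. Hence
\begin{equation}\label{eq:Lambda}
 \Lambda\text{ is the pro-$2$ completion of }
 F/\langle\!\langle x_1^2,\ldots,x_{11}^2,(x_1\cdots x_{11})^2\rangle\!\rangle.
\end{equation}

\begin{proposition}\label{prop:Pi}
The kernel of $\spe$ is normal in $\Lambda$. The quotient
$\Pi=\Lambda/\ker\spe$ is isomorphic to the pro-$2$ completion of $V*V*V*V$.
\end{proposition}

\begin{proof}
The automorphisms of $\cC_R$ in $V$ lift to its maximal pro-$2$ \'etale cover.
Let $\Pi$ be the group of all these lifts. It is an extension of $V$ by $H_s$.
Restriction to the fibre at $\bar b$ identifies $\Pi$ with
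$\Lambda/\ker\spe$. Restriction to the closed fibre identifies it with the
Galois group over $\overline{\mathbb F}_2(x)$ of the maximal pro-$2$ \'etale
cover of $C_s$.

Choose an inertia subgroup $V_j\subset\Pi$ above each of the four branch points
of $C_s\to\PP^1$. By Proposition~\ref{prop:model}, each $V_j$ maps
isomorphically onto $V$. These four subgroups generate $\Pi$. Otherwise they
would lie in an open subgroup of index two, which would define a connected
\'etale double cover of $\PP^1$. We thus get a surjection onto $\Pi$ from the
pro-$2$ completion of $V_0*\cdots*V_3$, compatible with the maps to $V$.

The kernel of $V_0*\cdots*V_3\to V$ is torsion-free of index four, and the free
product has Euler characteristic $4\cdot\frac14-3=-2$. So this kernel is free
of rank $9$, and its pro-$2$ completion surjects onto $H_s$. By \ref{F:DS}, the
group $H_s$ is free pro-$2$ of rank $1-4+4\cdot3=9$. A surjection between free
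pro-$2$ groups of the same finite rank is an isomorphism, which proves the
proposition.
\end{proof}

\subsection{Quotients of genus three and two}

The following result is needed only for Theorem~\ref{thm:genus}.

\begin{proposition}\label{prop:quotients}
Let $C$ be a fibre of $\cC$ over an algebraically closed field $\Omega$ of
characteristic zero. There are \'etale Galois covers
$C\to C^{(3)}\to C^{(2)}$ of degrees four and two, where $C^{(3)}$ has genus
three and $C^{(2)}$ has genus two.
\end{proposition}

\begin{proof}
Let $w$ be a coordinate on the quotient of the $x$-line by
$\{v_0,v_1,v_2,v_3\}$, with $w(0)=0$ and $w(\infty)=\infty$. The map $\rho$
descends to the quotient. Since $w$ is unramified at $0$, we have
$w\circ\rho=\omega w$. The three branch points of $w$ are permuted cyclically
by $\rho$, so after scaling they are $1,\omega,\omega^2$. Put $t=w(a)$. As $a$
has trivial stabilizer in $A$, we have $t\ne0,\infty$ and $t^3\ne1$. The points
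$a_{0,l},\ldots,a_{3,l}$ form the fibre $w=\omega^lt$. Therefore
\[
 \Omega(C)=\Omega(w)\Biggl(\sqrt{\frac{w-\omega^l}{w-1}},\
           \sqrt{\frac{w-\omega^lt}{w-t}}\ :\ l=1,2\Biggr),
\]
where the first two square roots generate $\Omega(x)$.

Put $m=w+t/w$ and $m_l=\omega^l+\omega^{-l}t$. For $l=1,2$, define
\[
 g_l=\frac{m-m_l}{m-m_0}
    =\frac{w-\omega^l}{w-1}\cdot\frac{w-\omega^{-l}t}{w-t}.
\]
The involution $w\mapsto t/w$ permutes the six distinct points $\omega^l$,
$\omega^lt$ without fixing any of them. Hence $m_0,m_1,m_2,\pm2\sqrt t$ are
five distinct points of the $m$-line. Since $m^2-4t=(w-t/w)^2$, we have
inclusions
\[
 \Omega(m)\bigl(\sqrt{g_1},\sqrt{g_2(m^2-4t)}\bigr)\ \subset\
 \Omega(w)\bigl(\sqrt{g_1},\sqrt{g_2}\bigr)\ \subset\ \Omega(C).
\]
Both steps are Galois, of degrees two and four. The first field is a
$V$-extension of $\Omega(m)$ with five branch points, so it has genus two. The
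second is a $V$-extension of $\Omega(w)$ with six branch points, so it has
genus three. The values of $2g-2$ for the three fields are $2$, $4$ and $16$.
By Riemann--Hurwitz, both covers are \'etale.
\end{proof}

\section{Invariant quotients}\label{sec:invariant}

By \ref{F:split}, the group $\pi_1(\cB,\bar b)$ acts on $H$. Let
\[
 G,\quad G^{\geo},\quad G_T\ \subset\ \Aut(H)
\]
be the images of $\pi_1(\cB)$, $\pi_1(B_\C)$ and $\pi_1(T)$. Since $\cB$ is
normal, $\pi_1(B)$ surjects onto $\pi_1(\cB)$. In particular, $G^{\geo}$ is
normal in $G$. We will find an infinite quotient of $H_s$ that is invariant
under $G_T$ and under an open subgroup of $G^{\geo}$.

\subsection{The arithmetic monodromy}

The first part of the next proposition is an instance of Iwasawa's argument on
extensions ramified at a single prime \cite{Iwasawa}.

\begin{proposition}\label{prop:arithmetic}
The group $G$ is a pro-$2$ group, and $G=G^{\geo}G_T$. Moreover,
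$\spe\circ\sigma=\spe$ for every $\sigma\in G_T$.
\end{proposition}

\begin{proof}
Under $V$, the space $H^1(\cC_{\bar b},\Q_2)$ is the direct sum of the first
cohomology groups of the three hyperelliptic quotients
$y^2=\phi_l\phi_{l'}$, where $l<l'$. Their Weierstrass points are all rational
over $k(B)$, and so are the $2$-torsion points of their Jacobians. Hence $G$
preserves a lattice in $H^1(\cC_{\bar b},\Q_2)$ and acts trivially on it modulo
$2$. It follows that $G$ acts on $H^{\mathrm{ab}}\simeq\Z_2^{18}$, and thus on
$H/D_2H$, through a pro-$2$ group. The kernel of $\Aut(H)\to\Aut(H/D_2H)$ is
pro-$2$. Therefore $G$ is pro-$2$.

Suppose that $G^{\geo}G_T\ne G$. Then there is a surjection $G\to\Z/2$ that is
trivial on $G^{\geo}$ and on $G_T$. It defines a connected \'etale double cover
of $\cB$. This cover splits over $B_\C$, so its generic fibre is $B_{k'}$ for a
quadratic extension $k'/k$. The cover is \'etale at the generic point of each
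fibre of the smooth surjection $\cB\to\Spec\OO_k[1/2]$, so $k'/k$ is unramified
at all odd primes. The cover splits over $T$, which has the
$k_\fp^{\nr}$-point $u=0$, so $k'/k$ is unramified at $\fp$. This is impossible
because $k$ is totally complex of class number one.

Finally, the homomorphism $\pi_1(\cC_T)\to\pi_1(\cC_R)\to H_s$ induces $\spe$
on the fibre at $\bar b$. It is trivial on $P_*\pi_1(T)$, since $P$ extends
over $R$ and $\pi_1(\Spec R)=1$. The action of $\pi_1(T)$ on $H$ is conjugation
by $P_*\pi_1(T)$, which gives the last assertion.
\end{proof}

\subsection{Estimating the geometric monodromy}

The functions $z_1,\ldots,z_{11}$ map $B(\C)$ to the space of configurations of
eleven points in $\C$. Let $\fB\subset\PB_{11}$ be the image of
$\pi_1(B(\C),\bar b)$, and put
\[
 \fB_d=\fB\cap\gamma_d\PB_{11}.
\]
By \ref{B:Artin} and \eqref{eq:Lambda}, the group $\fB$ acts on $\Lambda$ and
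preserves $H$, and
\begin{equation}\label{eq:depth}
 \fB_d\text{ acts trivially on }\Lambda/D_{d+1}\Lambda.
\end{equation}

The resulting action on $H$ is the monodromy of the pointed family $(\cC,P)$.
To check the base points, consider for $b\in B(\C)$ the real ray
$z>\max_\alpha|z_\alpha(b)|$. It has a unique lift to $\cC_b(\C)$ along which
$y_1/\sqrt z$ and $y_2/\sqrt z$ tend to $1$ as $z\to+\infty$. This lift ends at
$P$ and varies continuously with $b$. It therefore gives a homotopy of sections
between $P$ and a lift of the base point used in \ref{B:Artin}. By the
comparison of topological and \'etale fundamental groups, the image of $\fB$ in
$\Aut(H)$ is a dense subgroup of $G^{\geo}$.

\begin{proposition}\label{prop:growth}
For every $d\ge1$, the group $\fB_d/\fB_{d+1}$ is free abelian of rank at most
$6^d$.
\end{proposition}

\begin{proof}
The group $\fB_d/\fB_{d+1}$ embeds in $\gamma_d\PB_{11}/\gamma_{d+1}\PB_{11}$,
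so it is free abelian by \ref{B:FR}. By Proposition~\ref{prop:rank}, the
pullback of the form \eqref{eq:KZ} to $B(\C)$ can be written as
\[
 \sum_{i=1}^6X_i\,\theta_i,\qquad X_i\in\mathfrak t_1,
\]
with scalar one-forms $\theta_i$. Let $\mathfrak l=\bigoplus_d\mathfrak l_d$ be
the graded Lie subalgebra of $\mathfrak t$ generated by $X_1,\ldots,X_6$. Then
$\dim\mathfrak l_d\le6^d$. The pulled-back connection form takes values in
$\mathfrak l$, so its monodromy lies in $\exp\widehat{\mathfrak l}$. In other
words, $\log\mu(w)\in\widehat{\mathfrak l}$ for all $w\in\fB$. By
\ref{B:Kohno}, the term of degree $d$ embeds $(\fB_d/\fB_{d+1})\otimes\C$ in
$\mathfrak l_d$.
\end{proof}

\subsection{An infinite invariant quotient}\label{sec:quotient}

\begin{proposition}\label{prop:quotient}
There are an infinite pro-$2$ group $Q$ and a surjection $q:H\to Q$ that
factors through $\spe$, such that $q\circ\sigma=q$ for all $\sigma$ in an open
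subgroup of $G^{\geo}$.
\end{proposition}

\begin{proof}
Take $\tau=4/25$. Then
\begin{equation}\label{eq:tau}
 6\tau=\frac{24}{25}<1,\qquad \frac4{(1+\tau)^2}-3=-\frac{23}{841}.
\end{equation}
Choose $m\ge1$ with $\sum_{d\ge m}(6\tau)^d<10^{-3}$. For each $d\ge m$, choose
elements of $\fB_d$ that lift a basis of $\fB_d/\fB_{d+1}$, and give each of
them weight $d$. By Proposition~\ref{prop:growth}, there are at most $6^d$ of
weight $d$.

Let $u_1,\ldots,u_{13}$ generate $\fB$, and choose $e\ge1$ with
$13\tau^e<10^{-3}$. The group $\Lambda/D_{e+1}\Lambda$ is finite, so there is
an integer $N\ge1$ such that each $u_i^N$ acts trivially on it. Give the
thirteen elements $u_i^N$ weight $e$.

Let $\mathcal W$ be the family of all the chosen elements, and write $d(w)$ for
the weight of $w$. By \eqref{eq:depth} and the choice of $N$, each
$w\in\mathcal W$ acts trivially on $\Lambda/D_{d(w)+1}\Lambda$. For
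$w\in\mathcal W$ and $1\le\alpha\le11$, let $r_{w,\alpha}$ be the image of
$w(x_\alpha)x_\alpha^{-1}$ in $\Pi$. Then $r_{w,\alpha}\in D_{d(w)+1}\Pi$, and
\[
 \sum_{w,\alpha}\tau^{d(w)+1}
 \le11\Bigl(\sum_{d\ge m}(6\tau)^d+13\tau^e\Bigr)
 <\frac{22}{1000}<\frac{23}{841}.
\]
Let $\Gamma$ be the quotient of $\Pi$ by the closed normal subgroup generated
by the $r_{w,\alpha}$. By Propositions~\ref{prop:Pi} and~\ref{prop:GS} and by
\eqref{eq:tau}, the group $\Gamma$ is infinite. Write
$\tilde q:\Lambda\to\Gamma$ for the quotient map.

Consider the subgroup $W=\{w\in\fB:\tilde q\circ w=\tilde q\}$. It contains
$\mathcal W$, because for $w\in\mathcal W$ the homomorphisms $\tilde q\circ w$
and $\tilde q$ agree on the generators $x_\alpha$. It also contains $\fB_m$.
Indeed, let $w\in\fB_m$ and $d\ge m$. Then $w$ is a word in the elements of
$\mathcal W$ times an element of $\fB_d$. By \eqref{eq:depth}, the maps
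$\tilde q\circ w$ and $\tilde q$ agree modulo $D_{d+1}\Gamma$. This holds for
all $d\ge m$, so they are equal.

The group $\fB/\fB_m$ is finitely generated and nilpotent. In such a group, the
$N$th powers of a generating set generate a subgroup of finite index. Hence $W$
has finite index in $\fB$, and the closure of its image in $\Aut(H)$ is open in
$G^{\geo}$. Put $Q=\tilde q(H)$ and $q=\tilde q|_H$. The group $Q$ has index at
most four in $\Gamma$, so it is infinite. By continuity, $q$ is invariant under
that open subgroup.
\end{proof}

\begin{proposition}\label{prop:cover}
There are a connected finite \'etale cover $\cB'\to\cB$, a lift $T\to\cB'$ of
$T\to\cB$, and a homomorphism $\Psi:\pi_1(\cC_{\cB'})\to Q$ with the following
properties.
\begin{enumerate}[label=(\roman*)]
\item The curve $B'=\cB'_k$ is geometrically irreducible.
\item The restriction of $\Psi$ to the fundamental group of any geometric fibre
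of $\cC_{\cB'}\to\cB'$ is surjective, and $\Psi$ is trivial on
$P_*\pi_1(\cB')$.
\item The restriction of $\Psi$ to $\pi_1(\cC_T)$ factors through
$\pi_1(\cC_R)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $G'=\{\sigma\in G:q\circ\sigma=q\}$. This is a closed subgroup of $G$. It
contains an open subgroup of $G^{\geo}$ by Proposition~\ref{prop:quotient}. It
contains $G_T$ by Proposition~\ref{prop:arithmetic}, since $q$ factors through
$\spe$. The equality $G=G^{\geo}G_T$ now shows that $G^{\geo}$ acts
transitively on $G/G'$, and that $G/G'$ is finite.

Let $\cB'\to\cB$ be the pointed cover corresponding to $G'$. Transitivity of
$G^{\geo}$ means that $B'_\C$ is connected, and this proves (i) because $B'$ is
smooth. The inclusion $G_T\subset G'$ gives a pointed lift $T\to\cB'$.

By \ref{F:split}, $q$ extends to a homomorphism $\Psi$ that is trivial on the
section. It is surjective on the fibre at $\bar b$. It is then surjective on
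every geometric fibre, since the geometric connectedness of the fibres of a
finite \'etale cover of $\cC_{\cB'}$ is constant on the connected base $\cB'$.
This proves (ii).

For (iii), write $q=\bar q\circ\spe$ with $\bar q:H_s\to Q$. The composite
\[
 \pi_1(\cC_T)\longrightarrow\pi_1(\cC_R)\longrightarrow H_s
 \xrightarrow{\ \bar q\ }Q
\]
extends $q$ and is trivial on $P_*\pi_1(T)$. By the uniqueness in
\ref{F:split}, it is the restriction of $\Psi$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:tower}}

Keep the notation of Proposition~\ref{prop:cover}. For $u_0$ in the maximal
ideal of $\OO^{\nr}$, the substitution $u\mapsto u_0$ defines a homomorphism
$R\to\OO^{\nr}$. It gives a $k_\fp^{\nr}$-point of $T$, whose image in $B'$ we
denote by $b(u_0)$.

\begin{proposition}\label{prop:point}
There are a finite extension $K/k$ and a point $b\in\cB'(\OO_K[1/2])$ with the
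following property. Every place of $K$ above $2$ is induced by a $k$-embedding
$K\to k_\fp^{\nr}$ that sends $b$ to $b(u_0)$ for some $u_0$.
\end{proposition}

\begin{proof}
Since $B'$ is of finite type, the morphism $T\to B'$ factors through
$\Spec\OO_L[[u]][1/2]$ for some finite unramified extension $L/k_\fp$. Let
$\mathfrak m_L$ be the maximal ideal of $\OO_L$, and put
\[
 \Omega_0=\{b(u_0):u_0\in\mathfrak m_L\}\subset B'(L).
\]
The map $4(1+u_0)\mapsto b(u_0)$ is given by convergent power series. It is
therefore a continuous section of the local homeomorphism $B'(L)\to B(L)$ over
the open disc $4(1+\mathfrak m_L)$. Hence $\Omega_0$ is open. Let $\Omega_\fp$
be the union of its conjugates under $\Gal(L/k_\fp)$.

The scheme $\cB'$ is connected and regular, so it is irreducible. It is finite
\'etale over $\cB$, so it surjects onto $\Spec\OO_k[1/2]$. Its generic fibre is
smooth and geometrically irreducible. Apply Proposition~\ref{prop:MB} with
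$\Sigma=\{\fp\}$ and $L_\fp=L$ to obtain $K$ and $b$. A place of $K$ above $2$
is induced by a $k$-embedding $K\to L$, and this embedding sends $b$ into
$\Omega_\fp$. Composing with an element of $\Gal(L/k_\fp)$ does not change the
place, so we may assume that $b$ is sent into $\Omega_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
Take $K$ and $b$ as in Proposition~\ref{prop:point}. The pullback $\cC_b$ is a
smooth curve of genus $9$ over $\OO_K[1/2]$. Let $C$ be its generic fibre, and
let $S$ be the minimal regular model of $C$ over $\OO_K$. By \ref{F:min}, $S$
agrees with $\cC_b$ over $\OO_K[1/2]$.

Let $v$ be a place of $K$ above $2$, with an embedding and an element $u_0$ as
in Proposition~\ref{prop:point}. The embedding identifies the strict
henselization of the completed local ring at $v$ with $\OO^{\nr}$. Over this
ring, $C$ has the smooth model obtained from $\cC_R$ by the substitution
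$u\mapsto u_0$. Good reduction is unchanged by completion, so by \ref{F:min}
the model $S$ is smooth above $v$, and
\begin{equation}\label{eq:local-model}
 S\times_{\OO_K}\Spec\OO^{\nr}\simeq\cC_R\times_{R,\,u\mapsto u_0}\Spec\OO^{\nr}.
\end{equation}
Thus $S$ is a smooth curve over $\OO_K$. By properness, the point $P\in C(K)$
extends to a section $s$.

Since $Q$ is an infinite pro-$2$ group, it has open normal subgroups
$Q=Q_0\supset Q_1\supset\cdots$ with $[Q:Q_n]=2^n$. The homomorphism $\Psi$
defines a tower of \'etale $Q/Q_n$-covers of $\cC_{\cB'}$. Pull it back to
$\cC_b$, and let $C_n\to C$ be the generic fibres. By
Proposition~\ref{prop:cover}(ii), each $C_n$ is geometrically connected, and
$P$ splits completely in $C_n$.

Let $S_n$ be the normalization of $S$ in the function field of $C_n$. The
morphism $S_n\to S$ is finite, and it is \'etale over $\OO_K[1/2]$ by
construction. At a place $v$ above $2$, Proposition~\ref{prop:cover}(iii) and
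\eqref{eq:local-model} show that the cover $C_n\to C$, after base change to
$k_\fp^{\nr}$, extends to a finite \'etale cover of $S_{\OO^{\nr}}$.
Normalization commutes with the regular base change $\OO_K\to\OO^{\nr}$, so
that cover is $(S_n)_{\OO^{\nr}}$. By faithfully flat descent, $S_n\to S$ is
\'etale above $v$. This proves (i).

It follows that $S_n$ is smooth and projective over $\OO_K$. Its generic fibre
is geometrically connected, and hence so are all its fibres. This proves (ii).
The inverse image of $s$ is finite \'etale over $\OO_K$, and its generic fibre
consists of $2^n$ rational points. This proves (iii). Finally, the connectedness
of $(S_n)_{\overline K}$ shows that $\pigeom(S)$ surjects onto $Q/Q_n$ for
every $n$, so it is infinite.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conductor}]
Riemann--Hurwitz gives $g(C_n)-1=2^n(9-1)$. The $2^n$ sections above $s$ give
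distinct $K$-points. The model $S_n$ is smooth, so $C_n$ and its Jacobian have
good reduction everywhere.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:genus}}

If $g\le1$, then $\pi_1(S_{\overline K})$ is abelian, and so is $\pigeom(S)$.
By \cite[Theorem~A]{Steklov}, the geometric fundamental group of a normal
scheme that is flat, surjective and of finite type over $\OO_K$, with
geometrically connected generic fibre, has finite abelianization. Hence
$\pigeom(S)$ is finite.

For $g\ge2$, it suffices to construct a smooth curve of genus $g$ with finite
\'etale covers of unbounded degree whose generic fibres are geometrically
connected. Indeed, $\pigeom$ acts transitively on the fibres of such covers.
This property survives any finite extension of $K$. We may therefore enlarge
$K$ freely, and in particular we may assume that there is a section.

Start with the tower $S_n\to S$ constructed above. Enlarge $K$ so that the
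covers of Proposition~\ref{prop:quotients} and their automorphisms are defined
over $K$. Applying Proposition~\ref{prop:free} twice gives finite \'etale
morphisms
\[
 S_n\longrightarrow S\longrightarrow S^{(3)}\longrightarrow S^{(2)},
\]
where $S^{(3)}$ and $S^{(2)}$ are smooth curves over $\OO_K$ of genus three and
two. This settles $g=2$ and $g=3$. The remaining genera come from ramified
double covers, as in \cite[Section~2.3]{KP}, but we must keep all fibres
smooth.

\begin{proposition}\label{prop:double}
Let $X$ be a smooth curve of genus two over $\OO_K$, and let $g\ge4$. After a
finite extension of $K$, there are a smooth curve $X'$ of genus $g$ over
$\OO_K$ and a finite morphism $X'\to X$ of degree two that is ramified on the
generic fibre.
\end{proposition}

\begin{proof}
Put $d=g-3$. Enlarge $K$ so that $X_K$ has a rational Weierstrass point, and
let $Z\subset X$ be its closure. The line bundle $\omega_{X/\OO_K}(-2Z)$ is
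trivial on the generic fibre. As all fibres are integral, it comes from the
base. So $2Z$ is a canonical divisor on every fibre.

Put $\mathcal L=\OO_X(dZ)$. On every fibre we have $h^0(Z)=1$, $h^0(2Z)=2$ and
$h^0(nZ)=n-1$ for $n\ge3$. The formation of $H^0(X,\mathcal L)$ and
$H^0(X,\mathcal L^2)$ therefore commutes with base change. Let $\mathcal V$ be
the vector bundle over $\Spec\OO_K$ that parametrizes pairs $(\alpha,\beta)$ of
sections of $\mathcal L$ and $\mathcal L^2$. The equation
\begin{equation}\label{eq:double}
 y^2+\alpha y=\beta
\end{equation}
in the total space of $\mathcal L$ defines a finite flat double cover of
$X\times_{\OO_K}\mathcal V$. By properness, the locus
$\mathcal U\subset\mathcal V$ over which this family of curves is smooth is
open.

We claim that $\mathcal U$ meets every geometric fibre of $\mathcal V$. On a
geometric fibre of $X$, let $\pi$ be the canonical map to $\PP^1$. It is
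separable of degree two, it is ramified at $Z$, and
$\mathcal L^2=\pi^*\OO(d)$. In characteristic different from two, take
$\alpha=0$, and let $\beta$ be the pullback of a form of degree $d$ with
distinct roots that are not branch points of $\pi$. Then $\beta$ has simple
zeros, and \eqref{eq:double} is smooth.

In characteristic two, pull back a form of degree $\lfloor d/2\rfloor$ with
distinct roots that are not branch points. If $d$ is odd, multiply by the
canonical section of $\OO(Z)$. This gives a section $\alpha$ of $\mathcal L$
with simple zeros. Choose a section $\beta_0$ of $\mathcal L^2$ that vanishes
at none of them, and put $\beta=\lambda^2\beta_0$. The cover \eqref{eq:double}
is \'etale where $\alpha\ne0$. Above a zero $p$ of $\alpha$, in local
coordinates, it is smooth provided that
\[
 \lambda\,\alpha'(p)\sqrt{\beta_0(p)}+\lambda^2\beta_0'(p)\ne0.
\]
Since $\alpha'(p)\beta_0(p)\ne0$, this holds for all but finitely many
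$\lambda$. The claim follows.

By Proposition~\ref{prop:MB} with $\Sigma=\varnothing$, the scheme $\mathcal U$
has a point over the ring of integers of a finite extension of $K$. Let $X'$ be
the corresponding double cover. It is smooth and projective. Its generic fibre
is branched at the zeros of $\alpha^2+4\beta$, which are simple by smoothness,
so there are $2d>0$ branch points. The generic fibre is therefore geometrically
connected, as are all the other fibres. Its genus is $3+d=g$ by
Riemann--Hurwitz.
\end{proof}

Apply Proposition~\ref{prop:double} to $X=S^{(2)}$, and consider the finite
\'etale covers $X'\times_XS_n\to X'$. The ramified quadratic extension
$\overline K(X')/\overline K(X)$ is not contained in the unramified extension
$\overline K(S_n)/\overline K(X)$, so the two are linearly disjoint. These
covers therefore have geometrically connected generic fibres, and their degrees
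are unbounded. Hence $\pigeom(X')$ is infinite. This completes the proof of
Theorem~\ref{thm:genus}.\qed

\end{document}
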